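\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\R}{\mathbb R}
\newcommand{\pO}{\mathfrak p_\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Bochner--Riesz means on strictly convex domains]{Bochner--Riesz means and Stein's square function on strictly convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
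Let $\cL$ be the Dirichlet or Neumann Laplacian of a compact $n$-dimensional Riemannian manifold with strictly convex boundary, such as a Euclidean ball. Whispering gallery modes violate the Stein--Tomas estimate for spectral clusters, and sharp Bochner--Riesz theorems for $\cL$ have been confined to the exponents at which that estimate survives.

We prove that for $2\le n\le5$ Sogge's theorem for closed manifolds nevertheless holds in its whole range: the means converge in $L^p$ when $\frac{2(n+1)}{n-1}\le\max\{p,p'\}<\infty$ and $\alpha>n|\frac12-\frac1p|-\frac12$. This lowers the exponent from $8$ to $6$ in the plane and from $5$ to $4$ in dimension three. For $n\ge6$ we obtain a partial improvement. In the same ranges we prove a sharp H\"ormander multiplier theorem and, for $p>2$, sharp bounds for Stein's square function and the maximal Bochner--Riesz operator.
\end{abstract}

\maketitle
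\tableofcontents

\section{Introduction and Main results}

\subsection{Bochner--Riesz means and Stein's square function}
A basic question about an eigenfunction expansion is how much smoothing it needs in order to converge in $L^p$. For a non-negative self-adjoint operator $\cL$, the Bochner--Riesz means and Stein's square function are
\[
S_R^\alpha(\cL)=\Big(1-\frac{\cL}{R^2}\Big)_+^\alpha,\qquad
\mathfrak S^\alpha(\cL)f=\Big(\int_0^\infty|\partial_RS_R^\alpha(\cL)f|^2R\,dR\Big)^{1/2}.
\]
In dimension $n\ge2$ we put
\[
\gamma(p)=\big|\tfrac12-\tfrac1p\big|,\qquad
\alpha_n(p)=\max\{n\gamma(p)-\tfrac12,0\},\qquad p_*=\tfrac{2(n+1)}{n-1},
\]
so that $\alpha_n(p_*)=1/p_*$. On $\R^n$ the condition $\alpha>\alpha_n(p)$ is necessary for the $L^p$-boundedness of $S_R^\alpha$ when $p\ne2$. It is sufficient for $n=2$ \cite{CS}, and for $p\ge p_*$ by the Stein--Tomas theorem and an argument of Fefferman and Stein \cite{Fe}. A proof of sufficiency for $n=3$ appears in the preprint \cite{OA}. Sharp bounds for $\mathfrak S^\alpha$ with $p\ge p_*$ are due to Christ \cite{Ch} and Seeger \cite{Se}.

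On a compact manifold the Stein--Tomas theorem is replaced by the spectral cluster estimate
\begin{equation}\label{cluster}
\|\mathbf 1_{[\lambda,\lambda+1)}(\sqrt\cL)f\|_{L^p}\le C(1+\lambda)^{\alpha_n(p)}\|f\|_{L^2},\qquad\lambda\ge0.
\end{equation}

\begin{theorem}[Sogge \cite{So87,So88}]\label{thm:sogge}
Let $\cL$ be the Laplacian of a closed manifold and $p\ge p_*$. Then \eqref{cluster} holds, and the operators $S_R^\alpha(\cL)$ are uniformly bounded on $L^p$ for $\alpha>\alpha_n(p)$.
\end{theorem}

For the corresponding multiplier and maximal theorems see \cite{SeSo,CLSY}. A boundary changes the picture. Grieser \cite{Gr} observed that the whispering gallery modes of the disc, which live within distance $\lambda^{-2/3}$ of the circle, violate \eqref{cluster} for $2<p<8$. In the ball of $\R^n$ they do so for $2<p<\frac{6n+4}{3n-4}$, a range that always contains $p_*$; see \cite{SS}. After work on $p=\infty$ by Sogge \cite{So02} and Xu \cite{Xu}, the following was proved.

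\begin{theorem}[Smith--Sogge \cite{SS}]\label{thm:SS}
For the Dirichlet or Neumann Laplacian of a compact manifold with smooth boundary, \eqref{cluster} holds for $p\ge8$ if $n=2$, for $p\ge5$ if $n=3$, and for $p\ge4$ if $n\ge4$.
\end{theorem}

For strictly convex boundaries, the Dirichlet condition and $n\ge6$, the dispersive estimate of \cite{ILLP} together with \cite{KT} lowers $4$ to $\frac{2(2n-3)}{2n-7}$. Wherever \eqref{cluster} holds, it implies the sharp Bochner--Riesz theorem \cite{So87,COSY}. To our knowledge, all sharp results on strictly convex domains have come from this implication, which cannot reach $p_*$. This leaves the question of whether the summability statement of Theorem \ref{thm:sogge} remains true on such domains.

We answer it for $n\le5$, using the idea behind Singh's work \cite{Si} on Stein's square function on M\'etivier groups. That work builds on Niedorf \cite{Ni} and Christ \cite{Ch}. There the operator is split according to a conserved quantity, the central frequency. Each piece obeys its own truncated restriction estimate and lives on boxes thinner than metric balls. A weighted $L^2$ inequality, with a maximal function adapted to these boxes, converts their small volume into a gain. Related ideas occur in \cite{CO}, and Bochner--Riesz bounds on the Heisenberg group, where no Stein--Tomas theorem holds, are proved in \cite{MNSS}.

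In our problem the angle between a ray and the boundary replaces the central frequency. Rays of angle $\theta$ are reflected about $\theta^{-1}$ times per unit length, which costs at most $\theta^{-1/p_*}$ in \eqref{cluster}. They also stay in a layer of width $\theta^2$, which gains $\theta^{2\gamma(p_*)}$. The gain covers the cost when $n\le5$. Unlike the central frequency, the angle is not conserved, and we have to control it for times as long as $\theta^{-1}$. We obtain three results.
\begin{enumerate}
\item \textbf{Stein's square function:} boundedness with the Euclidean smoothness threshold (Theorem \ref{thm:square}).
\item \textbf{Sharp spectral multipliers:} a $p$-specific H\"ormander theorem and the Bochner--Riesz theorem (Theorem \ref{thm:mult}, Corollary \ref{cor:BR}).
\item \textbf{Maximal operators:} bounds for maximal spectral multipliers and the maximal Bochner--Riesz operator (Theorem \ref{thm:max}).
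\end{enumerate}

\subsection{Stein's square function on strictly convex domains}
From now on $(\Omega,g)$ is a compact connected Riemannian manifold of dimension $n\ge2$ with smooth boundary $Y$. We assume that $Y$ is strictly convex: its second fundamental form is definite, with the same sign as for a Euclidean ball. The operator $\cL=-\Delta_g$ carries either the Dirichlet or the Neumann condition. In the Neumann case, a multiplier defined only on $(0,\infty)$ is taken to annihilate constants.

We set
\[
\pO=p_*\qquad\text{for }2\le n\le5.
\]
For $n\ge5$, fix any $q_\Omega\in(p_*,\infty)$ at which \eqref{cluster} holds, and define $\pO>2$ by
\begin{equation}\label{defp}
\gamma(\pO)=\frac{(n-1)\gamma(q_\Omega)}{n-5+4(n+1)\gamma(q_\Omega)}.
\end{equation}
The two definitions agree for $n=5$. For $n\ge6$ we have $p_*<\pO<q_\Omega$. By Theorem \ref{thm:SS} one may always take $q_\Omega=4$, which gives $\pO=\frac{8(n-2)}{3n-7}<3$.

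\begin{theorem}\label{thm:square}
Let $\pO\le p<\infty$ and $\alpha>n(\frac12-\frac1p)$. Then
\[
\|\mathfrak S^\alpha(\cL)f\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}.
\]
\end{theorem}

\subsection{Sharp spectral multipliers on strictly convex domains}
Write $\|F\|_{L^2_{s,sloc}}=\sup_{t>0}\|\varphi F(t\,\cdot)\|_{L^2_s(\R)}$, where $0\ne\varphi\in C_c^\infty(0,\infty)$. The next theorem is the analogue of the result of Seeger and Sogge \cite{SeSo} for closed manifolds.

\begin{theorem}\label{thm:mult}
Let $\pO\le\max\{p,p'\}<\infty$ and $s>n\gamma(p)$. Then
\[
\|F(\cL)f\|_{L^p(\Omega)}\le C\|F\|_{L^2_{s,sloc}}\|f\|_{L^p(\Omega)}
\]
for all continuous $F:(0,\infty)\to\mathbb C$.
\end{theorem}

\begin{corollary}\label{cor:BR}
Let $\pO\le\max\{p,p'\}<\infty$ and $\alpha>\alpha_n(p)$. Then the operators $S_R^\alpha(\cL)$ are uniformly bounded on $L^p(\Omega)$, and $S_R^\alpha(\cL)f\to f$ in $L^p(\Omega)$ as $R\to\infty$ for every $f\in L^p(\Omega)$.
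\end{corollary}

\subsection{Maximal spectral multipliers and maximal Bochner--Riesz means}
As in Carbery's Euclidean theorem \cite{Ca}, the square function also controls maximal operators.

\begin{theorem}\label{thm:max}
Let $\pO\le p<\infty$, $s>n\gamma(p)$ and $\alpha>\alpha_n(p)$. Then, for continuous $F$,
\[
\Big\|\sup_{t>0}|F(t\cL)f|\Big\|_{L^p}\le C\|F\circ\exp\|_{L^2_s(\R)}\|f\|_{L^p},\qquad
\Big\|\sup_{R>0}|S_R^\alpha(\cL)f|\Big\|_{L^p}\le C\|f\|_{L^p}.
\]
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The thresholds are sharp. Blowing up at an interior point, as in \cite{KST}, transplants uniform bounds for $S_R^\alpha(\cL)$ to $\R^n$, so $\alpha>\alpha_n(p)$ is necessary. A lower threshold in any of the three theorems would contradict this.
\item For $n\ge6$ the range $p_*\le p<\pO$ is not settled here. We make no claim about boundaries that are not strictly convex.
\item Decomposing by angle and summing over pieces of length $\theta$ is the strategy of Smith and Sogge \cite{SS}. The operator $Z$ in Subsection \ref{sub:Z} quantizes the classical adiabatic invariant of glancing rays; see \cite{KR,La,Me}. We need no boundary parametrix.
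\end{enumerate}
\end{remark}

\noindent\textbf{Notational conventions:}
\begin{itemize}
\item $\|\cdot\|$ is an $L^2$ norm or an $L^2$ operator norm, and $\|\cdot\|_E$ is the $L^2$ norm on a set $E$. Inner products are linear in the first entry.
\item $h>0$ is small unless stated otherwise, and $\|v\|_{H^k_h}=\sum_{j\le k}h^j\|\nabla^jv\|$.
\item Constants in $\lesssim$ and $O(\cdot)$ depend only on $\Omega$, the exponents and fixed cutoffs.
\item $\chi$ is a fixed smooth function with $0\le\chi\le1$, $\chi=1$ on $[0,1]$ and support in $[0,2)$.
\end{itemize}

\noindent\textbf{Structure of the article:}
Section \ref{sec:prelim} constructs an almost conserved quantity and proves a truncated restriction estimate. Section \ref{sec:square} contains the weighted $L^2$ inequality and the proof of Theorem \ref{thm:square}. The applications are derived in Section \ref{sec:appl}.

\section{Preliminaries and useful estimates on strictly convex domains}\label{sec:prelim}

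\subsection{Preliminaries near the boundary}
Let $x$ be the distance to $Y$. After multiplying $g$ by a constant, normal coordinates identify $\{x\le8\}$ with $[0,8]\times Y$, and there $g=dx^2+g_x$. Strict convexity means that
\begin{equation}\label{convex}
\partial_x|\eta|^2_{g_x}\big|_{x=0}>0\q\text{for }0\ne\eta\in T^*Y.
\end{equation}
We also regard functions supported in this collar as functions on $X=[0,\infty)\times Y$, with the product measure. The two sets of $L^p$ norms are equivalent. Put
\[
P=h^2\cL,\qquad D=-ih\partial_x,\qquad Q_x=-h^2\Delta_{g_x}.
\]
In the collar, $P=D^2+h\beta D+Q_x$ with $\beta$ smooth.

Throughout this section $\nu\in[\frac14,4]$, $h\le\ell\le1$, and $h^{1/3}\le\theta\le1$. For $v\in\dom\cL$ define
\[
\cN_\ell(v)=\ell^{-1/2}\|v\|+\ell^{1/2}h^{-1}\|(P-\nu)v\|.
\]
Elliptic regularity gives
\begin{equation}\label{ell}
\|v\|_{H^2_h}\lesssim\|v\|+\|(P-\nu)v\|\lesssim\ell^{1/2}\cN_\ell(v).
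\end{equation}

We use the standard semiclassical calculus on $Y$ \cite[Chapter 14]{Zw}. Operators on $Y$ preserve both boundary conditions. If $E$ has order at most $0$, then $\|[P,\chi(x)E]v\|\lesssim h\|v\|_{H^2_h}$, so
\begin{equation}\label{tang}
\cN_\ell(\chi(x)Ev)\lesssim\cN_\ell(v).
\end{equation}
Let $\mathfrak T$ be the class of operators on $Y$ of the form constant plus compactly microlocalized. It is closed under products and under $\frac ih[\cdot,\cdot]$, and it contains $\psi(Q_0)$ for $\psi\in C_c^\infty$. A compactly microlocalized operator has kernel
\begin{equation}\label{kerY}
O\big(h^{1-n}(1+d(y,y')/h)^{-L}\big)\q\text{for every }L.
\end{equation}
In particular $\|[E,\varphi]\|\lesssim h\|\varphi\|_{C^1(Y)}$ for $E\in\mathfrak T$.

\subsection{\texorpdfstring{$L^2\to L^{p_*}$}{L2 to Lp} estimates in layers}
Convexity is not used in this subsection.

\begin{lemma}\label{lem:int}
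Let $w\in\dom\cL$. The estimate $\|w\|_{L^{p_*}}\lesssim h^{-1/p_*}\cN_\ell(w)$ holds in each of the following cases:
\begin{enumerate}
\item[(a)] $w$ vanishes near $Y$;
\item[(b)] $\supp w\subset\{x\le4h/\ell\}$;
\item[(c)] $\ell\le h^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a closed manifold the estimate follows from Theorem \ref{thm:sogge}, applied to each unit cluster, and from the Cauchy--Schwarz inequality, because
\[
\sum_{k\ge0}(1+k)^{2/p_*}(1+\ell h^{-1}|h^2k^2-\nu|)^{-2}\lesssim h^{-2/p_*}\ell^{-1}.
\]
Embedding $\Omega$ in a closed manifold gives (a). In case (b), \eqref{ell} yields $\|(P-D^2-Q_0)w\|\lesssim h\ell^{-1/2}\cN_\ell(w)$. So the closed case applies to the odd (Dirichlet) or even (Neumann) extension of $w$ to the product $(\R/16\mathbb Z)\times Y$. In case (c), \eqref{ell} yields $\cN_\ell(\chi(x/\ell)w)\lesssim\cN_\ell(w)$. Apply (b) to $\chi(x/\ell)w$ and (a) to the rest.
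\end{proof}

The next lemma is of Rellich--Morawetz type. Part (c) is a form of Tataru's trace estimate \cite{Ta}.

\begin{lemma}\label{lem:mor}
Let $w\in\dom\cL$ be supported in $\{x\le4\}$.
\begin{enumerate}
\item[(a)] If $\rho\ge h^{2/3}$, then
$\|Dw\|^2_{\{x\le\rho\}}\lesssim\rho\,\cN_\ell(w)\big((\ell+h^{1/3})\cN_\ell(w)+\ell^{-1/2}\|Dw\|\big)$.
\item[(b)] If $I\subset Y$ is a ball of radius $O(\theta)$, then
$\|w\|_{\R_+\times I}\lesssim\theta^{1/2}\cN_\ell(w)+\|Dw\|$.
\item[(c)] $\|w\|_{L^2(Y)}\lesssim h^{-1/3}\cN_1(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathsf X$ be a real vector field tangent to $Y$. Using the quadratic form of $\cL$ and the divergence theorem, we get for either boundary condition
\[
\operatorname{Re}\ip{(P-\nu)w}{2\mathsf Xw+(\dv\mathsf X)w}
=h^2\operatorname{Re}\int_\Omega\Big(2g(\nabla_{\nabla w}\mathsf X,\nabla\bar w)+\bar w\,g(\nabla w,\nabla\dv\mathsf X)\Big).
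\]
Take $\mathsf X=\Phi(\sigma/\rho)\nabla\sigma$, where $\Phi=\arctan$, $h^{2/3}\le\rho\le4$, and either $\sigma=x$ or $\sigma$ is a smooth function of $y\in Y$. In both cases $\mathsf X$ is tangent to $Y$. Put $w_\sigma=h\,g(\nabla\sigma,\nabla w)$. Since $|\Phi''|\le\Phi'$, the right side is at least
\[
\frac2\rho\int\Phi'(\sigma/\rho)|w_\sigma|^2-\frac{Ch}{\rho^2}\int\Phi'(\sigma/\rho)|w_\sigma||w|-C\|w\|^2_{H^1_h}.
\]
The middle term is absorbed at the cost of $Ch^2\rho^{-3}\|w\|^2\le C\|w\|^2$. Also $\dv\mathsf X=O(\rho^{-1})$ and $h/\rho\le h^{1/3}$. Hence
\begin{equation}\label{mor}
\frac1\rho\int\Phi'(\sigma/\rho)|w_\sigma|^2\lesssim\|w\|^2_{H^1_h}+h^{-1}\|(P-\nu)w\|\big(\|w_\sigma\|+h^{1/3}\|w\|\big).
\end{equation}
With $\sigma=x$ this gives (a). Larger $\rho$ are covered by the support assumption.

For (b), fix finitely many functions $\sigma_i$ whose differentials span every cotangent space of $Y$. Apply \eqref{mor} with $\rho=\theta$ and $\sigma=\sigma_i-\sigma_i(y_0)$, where $y_0$ is the center of $I$. This gives $\|h\nabla_yw\|^2_{\R_+\times2I}\lesssim\theta\,\cN_\ell(w)^2$. Let $\varphi(y)$ be a cutoff to $2I$ with $\varphi=1$ on $I$ and $|\nabla\varphi|\lesssim\theta^{-1}$. Pairing $(P-\nu)w$ with $\varphi^2w$ yields
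\[
\nu\|\varphi w\|^2\le\|\varphi h\nabla w\|^2+C(h/\theta)\cN_\ell(w)^2.
\]
Since $h/\theta\le\theta$, (b) follows.

For (c), use (a) with $\rho=h^{2/3}$ in the elementary inequality
$\|w\|^2_{L^2(Y)}\lesssim\rho^{-1}\|w\|^2+\rho h^{-2}\|Dw\|^2_{\{x\le\rho\}}$.
\end{proof}

Given $\ell\le\theta$, we call $w\in\dom\cL$ \emph{$(\theta,\ell)$-admissible} if
\[
\supp w\subset\{x\le4\},\qquad\cN_\ell(w)\lesssim1,\qquad\|Dw\|\lesssim\theta\ell^{1/2}.
\]

\begin{lemma}\label{lem:layer}
Let $U$ be $(\theta,\ell)$-admissible. Suppose that $\theta\le2h^{1/3}$, or that there is a $(\theta,\ell)$-admissible $V$ with
\begin{equation}\label{UV}
\|\theta^2U-D^2V\|_{\{x\le2\rho\}}\lesssim\theta^{3/2}\rho^{1/2}\qquad(h^{2/3}\le\rho\le\theta^2).
\end{equation}
Then $\|U\|_{L^{p_*}}\lesssim h^{-1/p_*}\log(1/h)$.
\end{lemma}

\begin{proof}
Let $\rho\ge h^{2/3}$. By Lemma \ref{lem:mor}(a), every admissible $w$ satisfies $\|Dw\|^2_{\{x\le2\rho\}}\lesssim\rho\theta$. We claim that
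\begin{equation}\label{nonconc}
\|U\|^2_{\{x\le\rho\}}\lesssim\rho/\theta.
\end{equation}
If $\rho\ge\theta^2/4$, this follows from $\|U\|^2\lesssim\ell\le\theta$. That covers the case $\theta\le2h^{1/3}$. Otherwise, pair $\theta^2U-D^2V$ with $\chi(x/\rho)^2U$ on $X$ and integrate by parts once. There is no boundary term, and $h/\rho\le\theta$, so
\[
\theta^2\|\chi(x/\rho)U\|^2\lesssim\rho\theta+\theta^{3/2}\rho^{1/2}\|\chi(x/\rho)U\|.
\]
This proves \eqref{nonconc}. With $\ell_\rho=\min\{\ell,\rho/\theta\}\ge h$, we now have
\[
\|U\|_{\{x\le2\rho\}}\lesssim\ell_\rho^{1/2},\qquad\|DU\|_{\{x\le2\rho\}}\lesssim\theta\ell_\rho^{1/2}.
\]
Write $U$ as a sum of $O(\log(1/h))$ pieces $U_\rho$, with $\rho=2^jh^{2/3}$. Here $U_\rho=\chi(x/\rho)U$ for $j=0$, and $U_\rho=(\chi(x/\rho)-\chi(2x/\rho))U$ for $j\ge1$. As $h/\rho^2\le\theta/\rho\le1/\ell_\rho$,
\[
h^{-1}\|(P-\nu)U_\rho\|\lesssim\ell^{-1/2}+(\theta/\rho+h/\rho^2)\ell_\rho^{1/2}\lesssim\ell_\rho^{-1/2}.
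\]
Thus $\cN_{\ell_\rho}(U_\rho)\lesssim1$. For $j\ge1$ apply Lemma \ref{lem:int}(a). For $j=0$ we have $\ell_\rho\le h^{1/3}$, so Lemma \ref{lem:int}(b) applies.
\end{proof}

\subsection{An almost conserved quantity}\label{sub:Z}
Choose $\psi_0,\psi_1,\psi_2\in C_c^\infty((0,\infty);[0,1])$ with $\psi_0=1$ on $[\frac18,8]$ and $\psi_{i+1}=1$ on $\supp\psi_i$. Put
\[
\Psi_i=\psi_i(Q_0),\qquad\chi_i=\chi(x/2^i),\qquad J_i=\chi_i\Psi_i,
\]
so that $J_1J_0=J_0$. On $X$ we use the model operator
\[
H=D^2+B(x),\qquad B(x)=\chi_2(x)\Big(\Psi_2\frac{Q_x+Q_x^*}2\Psi_2+x(1-\Psi_2^2)\Big),
\]
where adjoints refer to $L^2(Y,g_0)$. The $B(x)$ form a smooth family of self-adjoint elements of $\mathfrak T$. Hence $H$ is self-adjoint on the space of $u\in H^2(\R_+;L^2(Y))$ that satisfy the boundary condition. For $u\in\dom H$ we define $\cN_\ell(u)$ with $H$ in place of $P$. Then $\|u\|+\|Du\|\lesssim\ell^{1/2}\cN_\ell(u)$.

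The operator $Q_0$ is self-adjoint and commutes with each $\Psi_i$, and $Q_x-Q_0$ vanishes at $x=0$. Therefore
\begin{equation}\label{model}
\|(B(x)-Q_x)\Psi_i\|+\|[Q_x,\Psi_i]\|\lesssim hx\qquad(0\le x\le4,\ i=0,1).
\end{equation}

Let $b=B'(0)$. Its principal symbol is $b_0=\psi_2^2\,\partial_x|\eta|^2_{g_x}|_{x=0}+1-\psi_2^2$, which is bounded below by \eqref{convex}. This is our only use of convexity. Choose a self-adjoint $a\in\mathfrak T$ with principal symbol $b_0^{-2/3}$. For small $h$, both $a$ and $b$ are bounded above and below by positive constants.

Write $\dot E=\frac ih[B(0),E]$ for $E\in\mathfrak T$. The operator $\dot a$ is self-adjoint, and the choice of $a$ makes the principal symbol of $\frac32\dot ab+a\dot b$ vanish. Hence
\begin{equation}\label{transport}
\|\tfrac32\dot ab+a\dot b\|\lesssim h.
\end{equation}
Let $m\in C_c^\infty([0,\infty))$ satisfy $m(x)=x$ near $0$ and $0\le m\le\min\{x,m_0\}$, where $m_0>0$ is a small constant. On $\mathcal D=\{u\in\dom H:xu\in L^2(X)\}$ define
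\[
Z=a(D^2+xb)-\tfrac12\dot a\,mD,\qquad Z^\dagger=(D^2+xb)a-\tfrac12\dot a\,Dm.
\]
These operators are formally adjoint on $\mathcal D$. For a wave that meets $Y$ at angle $\theta$, $Z$ has size $\theta^2$. We use the norm
\[
\|u\|_{(\theta)}=\|u\|+\theta^{-1}\|Du\|+\theta^{-2}\big(\|D^2u\|+\|xu\|+\|x^{1/2}Du\|\big).
\]

\begin{lemma}\label{lem:A}
The map $Z+\theta^2:\mathcal D\to L^2(X)$ is bijective, and $A_\theta=\theta^2(Z+\theta^2)^{-1}$ has the following properties.
\begin{enumerate}
\item[(a)] $\|A_\theta w\|_{(\theta)}+\|A_\theta^*w\|_{(\theta)}\lesssim\|w\|$.
\item[(b)] $\|[A_\theta,\Psi_0]w\|\lesssim h\|w\|$, and $\|[A_\theta,\varphi]w\|_{(\theta)}\lesssim h\|\varphi\|_{C^1(Y)}\|w\|$.
\item[(c)] $\|[H,A_\theta]w\|\lesssim h\theta\|w\|$ for $w\in\dom H$.
\end{enumerate}
\end{lemma}

\begin{proof}
With either boundary condition, the Airy operator $-\partial_t^2+t$ on $\R_+$ is positive and invertible, and its domain consists of the $u\in H^2$ with $tu\in L^2$ that satisfy that condition. Diagonalize $b$ and rescale. It follows that $D^2+xb$ is non-negative and self-adjoint on $\mathcal D$, with $\|D^2u\|+\|xu\|\lesssim\|(D^2+xb)u\|$.

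So $K=D^2+xb+\theta^2a^{-1}$ is invertible, and $\theta^2\|u\|+\|D^2u\|+\|xu\|\lesssim\|Ku\|$. Integration by parts gives
\[
\|Du\|^2\le\|D^2u\|\|u\|,\qquad\|x^{1/2}Du\|^2\le\|D^2u\|\|xu\|+h\|Du\|\|u\|.
\]
As $h\le\theta^3$, we conclude that $\theta^2\|u\|_{(\theta)}\lesssim\|Ku\|$. In particular,
\[
\|mDu\|+\|D(mu)\|\le Cm_0^{1/2}\|Ku\|+C(m)h^{1/3}\|Ku\|.
\]
For small $m_0$ and $h$, the operators $Z+\theta^2$ and $Z^\dagger+\theta^2$ are therefore small perturbations of $aK$ and $Ka$. A Neumann series gives bijectivity and (a).

Part (b) follows from (a), the identity $[A_\theta,\Gamma]=\theta^{-2}A_\theta[\Gamma,Z]A_\theta$ for operators $\Gamma$ on $Y$, and the bounds for commutators in $\mathfrak T$.

For (c), let $z\in L^2(X)$, $u=A_\theta w$ and $u'=A_\theta^*z$. Put $\cC(S,S')=\ip{Su}{S'^\dagger u'}-\ip{S'u}{Su'}$, where $\dagger$ denotes the formal adjoint. Then $\theta^2\ip{[H,A_\theta]w}{z}=\cC(H,Z)$. Integration by parts gives
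\begin{align*}
\cC(D^2,aD^2)&=0,\\
\cC(D^2,xab)&=ih\ip{abDu}{u'}+ih\ip{abu}{Du'},\\
\cC(B,aD^2)&=\ip{[a,B]Du}{Du'}-ih\ip{B'aDu}{u'}-ih\ip{aB'u}{Du'},\\
\cC(B,xab)&=\ip{x[ab,B]u}{u'},\\
\cC(D^2,\dot amD)&=2ih\ip{m'\dot aDu}{Du'}-h^2\ip{m''\dot aDu}{u'},\\
\cC(B,\dot amD)&=\ip{m[\dot a,B]Du}{u'}-ih\ip{m\dot aB'u}{u'}.
\end{align*}
Each boundary term contains a factor $x$ or $m$, or pairs a boundary value with a normal derivative. Hence all of them vanish. Now insert
\begin{gather*}
B'=b+O(x),\qquad[E,B]=ih\dot E+O(hx),\qquad[a,b]=O(h),\\
m=x+O(x^2),\qquad m'=1+O(x).
\end{gather*}
The terms $ih\ip{abDu}{u'}$ and $ih\ip{abu}{Du'}$ cancel between the second and third lines. The term $ih\ip{\dot aDu}{Du'}$ cancels between the third and fifth, since the last two lines enter with coefficient $-\frac12$. The remaining main term is $ih\ip{x(\frac32\dot ab+a\dot b)u}{u'}$, and it is controlled by \eqref{transport}. Thus
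\begin{multline*}
h^{-1}|\cC(H,Z)|\lesssim\|Du\|\|xu'\|+\|xu\|\|Du'\|+\|x^{1/2}Du\|\|x^{1/2}Du'\|\\
+\|xu\|\|xu'\|+h(\|Du\|+\|xu\|)\|u'\|\lesssim\theta^3\|u\|_{(\theta)}\|u'\|_{(\theta)}.
\end{multline*}
Together with (a), this proves (c).
\end{proof}

By \eqref{model} and Lemma \ref{lem:A}, the maps $J_0:\dom\cL\to\dom H$, $J_1:\dom H\to\dom\cL$, and $a,A_\theta:\dom H\to\dom H$ are all bounded with respect to $\cN_\ell$.

Put $G_\theta=A_\theta J_0$. Let $\mathcal E_h$ be the span of the eigenfunctions of $P$ with eigenvalues in $[\frac12,2]$. If $\Gamma$ is a linear map from $\mathcal E_h$ to a Hilbert space, $\phi\in C_c^\infty(\R)$ and $N>0$, then Plancherel's theorem gives
\begin{equation}\label{planch}
N\int_\R\|\Gamma\phi(N(P-\nu))f\|^2d\nu=\frac1{2\pi}\int_\R|\widehat\phi(t)|^2\|\Gamma e^{itNP}f\|^2dt.
\end{equation}

\begin{lemma}\label{lem:G}
For $v\in\dom\cL$,
\begin{equation}\label{inter}
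\|(HG_\theta-G_\theta P)v\|\lesssim h\theta\|v\|_{H^1_h}+h^{3/2}\theta^{1/2}\|v\|_{L^2(Y)}\lesssim h\theta^{1/2}\|v\|_{H^1_h}.
\end{equation}
For $f\in\mathcal E_h$ and all $t\in\R$,
\begin{equation}\label{adiab}
\|G_\theta e^{itP/h}f\|\le\|G_\theta f\|+C\theta(1+|t|)\|f\|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{model},
\[
(HJ_0-J_0P)v=hxw_1+h^2w_2-hD(J_0\beta v),\qquad\|w_1\|+\|w_2\|\lesssim\|v\|_{H^1_h}.
\]
Lemma \ref{lem:A}(a) gives $\|A_\theta xw_1\|\lesssim\theta^2\|w_1\|$. If $\|z\|=1$ and $u'=A_\theta^*z$, then $\|Du'\|\lesssim\theta$ and $\|u'\|^2_{L^2(Y)}\le2h^{-1}\|u'\|\|Du'\|\lesssim\theta/h$. Integration by parts therefore gives
\[
\|A_\theta D(J_0\beta v)\|\lesssim\theta\|v\|+(h\theta)^{1/2}\|v\|_{L^2(Y)}.
\]
Together with Lemma \ref{lem:A}(c), this proves the first inequality in \eqref{inter}. The second follows from $\|v\|_{L^2(Y)}\lesssim h^{-1/2}\|v\|_{H^1_h}$.

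Now use \eqref{planch} with $N=1/h$ and $\Gamma$ the boundary trace, choosing $\phi$ with $|\widehat\phi|\ge1$ on $[-1,1]$. By Lemma \ref{lem:mor}(c) and \eqref{tang},
\[
\int_{-1}^1\|e^{isP/h}f\|^2_{L^2(Y)}ds\lesssim h^{-5/3}\int\|\phi((P-\nu)/h)f\|^2d\nu\lesssim h^{-2/3}\|f\|^2.
\]
The same bound holds on every time interval of length $2$. Duhamel's formula reads
\[
G_\theta e^{itP/h}f=e^{itH/h}G_\theta f-\frac ih\int_0^te^{i(t-s)H/h}(HG_\theta-G_\theta P)e^{isP/h}f\,ds.
\]
By the first inequality in \eqref{inter}, the last term has norm $\lesssim(\theta+h^{1/6}\theta^{1/2})(1+|t|)\|f\|$. Since $h^{1/6}\le\theta^{1/2}$, this proves \eqref{adiab}.
\end{proof}

\subsection{A truncated restriction estimate}
The following estimate shows that the loss in \eqref{cluster} is carried only by the part of the energy that lies at small angles. From now on $\theta$ is a power of $2$, and $\theta_0$ is the one in $[h^{1/3},2h^{1/3})$.

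\begin{proposition}\label{prop:trunc}
Let $v\in\dom\cL$ and $h\le\tau\le1$. Then
\begin{multline*}
\|v\|_{L^{p_*}}\lesssim h^{-1/p_*}\log^2\Big(\frac{2\tau}h\Big)\Big[\cN_\tau(v)\\
+\tau^{-1/2}\sum_{\theta_0\le\theta<\tau}\Big(\frac\tau\theta\Big)^{1/p_*}\Big(\|G_\theta v\|+\frac\tau h\|G_\theta(P-\nu)v\|\Big)\Big].
\end{multline*}
\end{proposition}

\begin{proof}
Write $p=p_*$ and normalize $\cN_\tau(v)=1$. By Lemma \ref{lem:int}(c) we may assume $\tau>h^{1/2}$, so that $\log(1/h)\lesssim\log(2\tau/h)$. We decompose
\[
v=(1-\chi_0)v+\chi_0(1-\Psi_0)v+J_1J_0v.
\]
The first term is covered by Lemma \ref{lem:int}(a).

\medskip\noindent\textbf{Estimate of the transversal part:}
Let $U=\chi_0(1-\Psi_0)v$ and $V=\chi_0Ev$, where $E$ has order $-2$ and principal symbol $(1-\psi_0(|\eta|^2))/(\nu-|\eta|^2)$. By \eqref{tang}, both are $(1,\tau)$-admissible. Moreover $U=(\nu-Q_0)V+O_{L^2}(h)$, and
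\[
(\nu-Q_0)V-D^2V=(\nu-P)V+(h\beta D+Q_x-Q_0)V.
\]
On $\{x\le2\rho\}$ the right side has norm $\lesssim h\tau^{-1/2}+\rho\lesssim\rho^{1/2}$ for $h^{2/3}\le\rho\le1$. So Lemma \ref{lem:layer}, with $\theta=1$, gives $\|U\|_{L^p}\lesssim h^{-1/p}\log(1/h)$.

\medskip\noindent\textbf{Decomposition by angle:}
Put $T_{\theta_0}=A_{\theta_0}$ and $u_{\theta_0}=G_{\theta_0}v$. For $\theta_0<\theta\le1$ put
\[
T_\theta=A_\theta-A_{\theta/2}=3\theta^{-2}ZA_\theta A_{\theta/2},\qquad u_\theta=(G_\theta+G_{\theta/2})v.
\]
Since the $A_\theta$ commute with one another,
\begin{equation}\label{dec}
J_0v=\sum_{\theta_0\le\theta\le1}T_\theta u_\theta+(1-A_1)(1+A_1)J_0v.
\end{equation}
We claim that for $u\in\dom H$,
\begin{equation}\label{short}
\|J_1T_\theta u\|_{L^p}\lesssim h^{-1/p}\log(1/h)\,\cN_\ell(u)\qquad(h\le\ell\le\theta).
\end{equation}
We claim the same bound for $1-A_1=ZA_1$ in place of $T_\theta$, with $\theta=1$.

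To see this, let $\cN_\ell(u)=1$. By Lemma \ref{lem:A}, $U=J_1T_\theta u$ is $(\theta,\ell)$-admissible, which suffices when $\theta=\theta_0$. For $\theta>\theta_0$ let $z=3A_\theta A_{\theta/2}u$. Then $V=J_1az$ is also admissible, and on $\{x\le2\}$,
\[
\theta^2U-D^2V=\Psi_1\big(xab-\tfrac12\dot a\,mD\big)z.
\]
On $\{x\le2\rho\}$ this has norm $\lesssim\rho\ell^{1/2}\le\theta^{3/2}\rho^{1/2}$ when $\rho\le\theta^2$. So \eqref{UV} holds, and Lemma \ref{lem:layer} gives \eqref{short}. For $1-A_1$ take $z=A_1u$.

By \eqref{short} with $\ell=\tau$, the last term of \eqref{dec} and each term with $\theta\ge\tau$ contribute $O(h^{-1/p}\log(1/h))$.

\medskip\noindent\textbf{Estimate for $\theta<\tau$:}
Write $u=u_\theta$ and $T=T_\theta$. Take boundedly overlapping balls $I_j\subset Y$ of radius comparable to $\theta$, and a smooth partition of unity $\{\varphi_j\}$ with $\supp\varphi_j\subset\frac12I_j$ and $\|\varphi_j\|_{C^1}\lesssim\theta^{-1}$. Then
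\begin{equation}\label{loc}
\|J_1Tu\|_{L^p}^p\lesssim\sum_j\|J_1T(\varphi_ju)\|_{L^p}^p+\sum_j\|[\varphi_j,J_1T]u\|_{L^p}^p.
\end{equation}

We first bound the commutators. If an operator $E$ on $Y$ satisfies \eqref{kerY}, then Young's inequality in $y$ and Sobolev's inequality in $x$ give
\[
\|Ez\|_{L^p(X)}\lesssim h^{-n\gamma(p)}(\|z\|+\|Dz\|),\qquad n\gamma(p)=\tfrac12+\tfrac1p.
\]
For $\varphi=\sum\pm\varphi_j$ we have $[\varphi,J_1T]=\chi_1[\varphi,\Psi_1]T+J_1[\varphi,T]$, and $(\theta/h)[\varphi,\Psi_1]$ satisfies \eqref{kerY}. With Lemma \ref{lem:A}(a),(b) this gives
\[
\|[\varphi,J_1T]u\|_{L^p}\lesssim h^{-1/2-1/p}(h/\theta)\|u\|\lesssim h^{-1/p}
\]
for all choices of signs. Since $p\ge2$, Khinchine's inequality bounds the second sum in \eqref{loc} by $Ch^{-1}$.

For the first sum we use \eqref{short} with $\ell=\theta$. Let $e_j=\|u\|_{\R_+\times I_j}$. By \eqref{kerY}, $\|[B,\varphi_j]u\|\lesssim(h/\theta)e_j+h^{n+1}\|u\|$. Hence
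\[
\cN_\theta(\varphi_ju)\lesssim\theta^{-1/2}e_j+\theta^{1/2}h^{-1}\|\varphi_j(H-\nu)u\|+h^n\|u\|.
\]
The last two terms have $\ell^2$ norm $\lesssim\cN_\tau(u)$ in $j$. Also $\sum e_j^2\lesssim\tau\cN_\tau(u)^2$.

Lemma \ref{lem:A}(a),(b) and $(1-\Psi_1)\Psi_0=0$ give $\|u-J_1u\|\lesssim\theta^2+h$ and $\|DJ_1u\|\lesssim\theta$. So Lemma \ref{lem:mor}(b), applied to $J_1u$, gives $\max_je_j\lesssim\theta^{1/2}\cN_\tau(u)+\theta$. Interpolating between $\ell^2$ and $\ell^\infty$,
\[
\Big(\sum_j\cN_\theta(\varphi_ju)^p\Big)^{1/p}\lesssim\Big(\frac\tau\theta\Big)^{1/p}\big(\cN_\tau(u)+\theta^{1/2}\big).
\]
Finally, \eqref{inter} shows that
\[
\cN_\tau(G_\theta v)\lesssim\tau^{-1/2}\|G_\theta v\|+\tau^{1/2}h^{-1}\|G_\theta(P-\nu)v\|+\theta^{1/2},
\]
and $(\tau/\theta)^{1/p}\theta^{1/2}\le1$. Summing over the $O(\log(1/h))$ values of $\theta$ completes the proof.
\end{proof}

\subsection{A maximal function adapted to the boundary layer}
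Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\Omega$, let $\mathbb B(z,t)$ denote metric balls, and put $t_0=100(1+\operatorname{diam}\Omega)$. For $\omega\ge0$ define
\[
\mathcal M_{r,s}\omega(z)=\sup_{0<t\le t_0}\Big(1+\frac{t^2}{x(z)}\Big)^{2s}\Big(t^{-n}\int_{\mathbb B(z,t)}\omega^r\Big)^{1/r}.
\]
This operator takes the place of the strong maximal function in \cite{Si}.

\begin{lemma}\label{lem:M}
If $1\le r<\kappa<\infty$, $s\ge0$ and $2s\kappa<1$, then $\mathcal M_{r,s}$ is bounded on $L^\kappa(\Omega)$.
\end{lemma}

\begin{proof}
It suffices to consider dyadic $t\le2t_0$. Those with $t^2\le x(z)$ contribute at most $C(\mathcal M\omega^r)^{1/r}$. For each of the others, H\"older's inequality and Fubini's theorem bound the $\kappa$-th power of the $L^\kappa$ norm by a constant times
\[
\int_\Omega\omega(z')^\kappa\,t^{-n}\int_{\mathbb B(z',t)\cap\{x<t^2\}}\Big(\frac{t^2}{x(z)}\Big)^{2s\kappa}dz\,dz'\lesssim t\|\omega\|_{L^\kappa}^\kappa.
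\]
These bounds are summable in $t$.
\end{proof}

\subsection{Kernel estimates and Littlewood--Paley theory}
Let $k_h(z,z')=h^{-n}(1+d(z,z')/h)^{-n-2}$, and write $\mathcal K_h$ for the operator with this kernel. Fix $\psi\in C_c^\infty(\frac12,2)$ with $\sum_{k\in\mathbb Z}\psi(2^{-k}\sigma)^3=1$ for $\sigma>0$.

\begin{lemma}\label{lem:ker}
For $F\in C_c^\infty(\R)$, the kernel of $F(P)$ is $O(k_h)$. If $N\ge1$ and $|u|\le N$, the kernel of $P^{iu}\psi(P)$ is $O(k_h)$ on the set where $d(z,z')\ge16Nh$.
\end{lemma}

\begin{proof}
By Sobolev embedding, the kernel of $\mathbf 1_{[0,\lambda]}(\sqrt\cL)$ is $O((1+\lambda)^n)$ on the diagonal. Hence $\mu(h\sqrt\cL)$ has kernel $O(h^{-n})$ whenever $|\mu(\sigma)|\le(1+|\sigma|)^{-n-1}$.

Let $\mu(\sigma)=|\sigma|^{2iu}\psi(\sigma^2)$. By non-stationary phase, $\widehat\mu$ and its derivatives are $O(|t|^{-L})$ for $|t|\ge8N$ and every $L$, uniformly in $N$. By finite propagation speed, the kernel at distance $d$ does not change if $\widehat\mu(t)$ is multiplied by $1-\chi(2h|t|/d)$. For $d\ge16Nh$ the resulting multiplier is $O((d/h)^{-n-2}(1+|\sigma|)^{-n-1})$. This proves the second claim. The first follows in the same way with $\mu(\sigma)=F(\sigma^2)$.
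\end{proof}

Put $\Lambda_k=\psi(2^{-k}\cL)$. The heat kernel of $\cL$ satisfies Gaussian upper bounds, so the Mikhlin multiplier theorem holds for $\cL$ on $L^p$, $1<p<\infty$ \cite{DOS}. By Khinchine's inequality and duality,
\begin{equation}\label{LP}
\Big\|\Big(\sum_k|\Lambda_kf|^2\Big)^{1/2}\Big\|_{L^p}\lesssim\|f\|_{L^p},\qquad
\Big\|\sum_k\Lambda_kf_k\Big\|_{L^p}\lesssim\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{L^p}.
\end{equation}
These inequalities extend to functions with values in a Hilbert space.

\section{Square functions on strictly convex domains}\label{sec:square}

\subsection{Local square function estimate}
For $h>0$ and $N\ge1$, define the frequency localized square function
\[
\cG_N^hf=\Big(\frac1N\int_{-N}^N|P^{iu}\psi(P)f|^2du\Big)^{1/2},\qquad P=h^2\cL.
\]

\begin{proposition}\label{prop:local}
Let $\pO\le p<\infty$, $\epsilon>0$ and $h_k=2^{-k/2}$. Then
\[
\Big\|\Big(\sum_k(\cG_N^{h_k}f_k)^2\Big)^{1/2}\Big\|_{L^p}\lesssim N^{\alpha_n(p)+\epsilon}\Big\|\Big(\sum_k|f_k|^2\Big)^{1/2}\Big\|_{L^p}.
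\]
\end{proposition}

As in \cite{Ch,Si}, we deduce this from a weighted $L^2$ inequality.

\begin{lemma}\label{lem:weighted}
Let $\pO<q<\infty$, $1/r=1-2/q$ and $\epsilon>0$. There is $s\in[0,\gamma(\pO))$ such that, for all $h>0$, $N\ge1$ and $\omega\ge0$,
\[
\int_\Omega(\cG_N^hf)^2\omega\lesssim N^{2\alpha_n(q)+\epsilon}\int_\Omega|f|^2\mathcal M_{r,s}\omega.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Choose $q>p$ with $\alpha_n(q)<\alpha_n(p)+\epsilon/2$, and let $\kappa=(p/2)'=1/(2\gamma(p))$. Then $r<\kappa$ and $2s\kappa=s/\gamma(p)<1$. Sum the inequality of Lemma \ref{lem:weighted} over $k$, apply H\"older's inequality and Lemma \ref{lem:M}, and take the supremum over $\|\omega\|_{L^\kappa}\le1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:weighted}]
If $h$ is bounded below, the range of $\psi(P)$ lies in a fixed finite-dimensional space. Then $\cG_N^hf\lesssim\|f\|$ pointwise, and the lemma follows from $\mathcal M_{r,s}\omega\gtrsim\|\omega\|_{L^1}$. So let $h$ be small, and put
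\[
\cG=\cG_N^h,\qquad\tau=\min\{Nh,1\},\qquad W=1+\frac{\tau^2}{x+h}.
\]
The main point is the estimate
\begin{equation}\label{wrest}
\|\cG f\|_{L^q}\lesssim N^{\alpha_n(q)}\log^3(2N)\,\tau^{-n\gamma(q)}\|W^sf\|.
\end{equation}

\medskip\noindent\textbf{Step 1: \eqref{wrest} holds for $q=p_*$ and $s=1/(2p_*)$.}
Let $f_0=\psi(P)f\in\mathcal E_h$. Choose $\phi\in C_c^\infty(-\frac18,\frac18)$ with $|\widehat\phi|\ge1$ on $[-1,1]$, and put $v_\nu=\phi(N\log(P/\nu))f_0$. Plancherel's theorem in the variable $\log\nu$ gives the pointwise bound
\begin{equation}\label{Gv}
(\cG f)^2\lesssim N\int_{1/4}^4|v_\nu|^2d\nu.
\end{equation}
We can write
\[
v_\nu=\Phi_\nu(N(P-\nu))f_0,\qquad N(P-\nu)v_\nu=\widetilde\Phi_\nu(N(P-\nu))f_0,
\]
where $\Phi_\nu$ and $\widetilde\Phi_\nu$ range over a bounded subset of $C_c^\infty([-1,1])$. Since $\tau/h\le N$, the spectral theorem gives $N\int\cN_\tau(v_\nu)^2d\nu\lesssim\tau^{-1}\|f_0\|^2$. We claim that
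\begin{equation}\label{Gsq}
\Big(N\int_{1/4}^4\|G_\theta\Phi_\nu(N(P-\nu))f_0\|^2d\nu\Big)^{1/2}\lesssim\|G_\theta f_0\|+\min\{1,\theta(1+Nh)\}\|f_0\|,
\end{equation}
and likewise for $\widetilde\Phi_\nu$. Expand in a Fourier series,
\[
\Phi_\nu(\sigma)=\sum_{j\in\mathbb Z}c_j(\nu)e^{ij\sigma}\chi(|\sigma|),\qquad|c_j(\nu)|\lesssim(1+|j|)^{-4}.
\]
Apply \eqref{planch} with $\Gamma=G_\theta$ to each term, and then use \eqref{adiab} or the bound $\|G_\theta\|\lesssim1$. This proves \eqref{Gsq}.

The estimate for $A_\theta^*$ in Lemma \ref{lem:A}(a) gives $\|G_\theta f_0\|\lesssim\|(1+x/\theta^2)^{-1}f_0\|$. Since $h\le\theta^2$, it follows that
\[
(\tau/\theta)^{1/p_*}\|G_\theta f_0\|\lesssim\|W^{1/(2p_*)}f_0\|.
\]
For the second term in \eqref{Gsq} we have
\[
(\tau/\theta)^{1/p_*}\min\{1,\theta(1+Nh)\}\le(\tau(1+Nh))^{1/p_*}\le(2Nh/\tau)^{1/p_*}.
\]
Now combine \eqref{Gv}, Minkowski's inequality and Proposition \ref{prop:trunc}. There are $O(\log(2N))$ values of $\theta$, so
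\[
\|\cG f\|_{L^{p_*}}\lesssim h^{-1/p_*}\tau^{-1/2}(Nh/\tau)^{1/p_*}\log^3(2N)\|W^{1/(2p_*)}f_0\|.
\]
The powers of $h$ cancel, and $\frac12+\frac1{p_*}=n\gamma(p_*)$. Finally, $W(z)\le W(z')(1+d(z,z')/h)$. By Lemma \ref{lem:ker} and Schur's test we may therefore replace $f_0$ by $f$.

\medskip\noindent\textbf{Step 2: \eqref{wrest} holds for every $q\in(\pO,\infty)$, with some $s<\gamma(\pO)$.}
Lemma \ref{lem:ker} and Minkowski's inequality give $\cG f\lesssim\mathcal K_h(\cG f)$. Also $h^{-1}\le N/\tau$. By Young's inequality, if \eqref{wrest} holds for some $q\ge p_*$, then it holds for all larger $q$ with the same $s$. This settles the case $n\le4$, because then
\[
\frac1{2p_*}=\frac{n-1}{4(n+1)}<\frac1{n+1}=\gamma(p_*).
\]
Let $n\ge5$. Each $v_\nu$ is a sum of $O(1/\tau)$ unit spectral clusters of $\sqrt\cL$. By \eqref{cluster},
\[
\|v_\nu\|_{L^{q_\Omega}}\lesssim h^{-\alpha_n(q_\Omega)}\tau^{-1/2}\|v_\nu\|.
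\]
With \eqref{Gv}, this proves \eqref{wrest} with $s=0$ for $q=q_\Omega$, and hence for all $q\ge q_\Omega$. For $p_*\le q\le q_\Omega$, complex interpolation with change of weight between this bound and Step 1 gives \eqref{wrest} with
\[
s=s(q)=\frac1{2p_*}\cdot\frac{\gamma(q_\Omega)-\gamma(q)}{\gamma(q_\Omega)-\gamma(p_*)}.
\]
This function is strictly decreasing, and \eqref{defp} says exactly that $s(\pO)=\gamma(\pO)$.

\medskip\noindent\textbf{Step 3: localization.}
If $Nh\ge1$, then $\tau=1$, and the lemma follows from \eqref{wrest} and H\"older's inequality, by taking $t=t_0$ in the definition of $\mathcal M_{r,s}$.

If $Nh<1$, partition $\Omega$ into sets $S_i\subset\mathbb B(z_i,\tau)$ such that the balls $\mathbb B_i=\mathbb B(z_i,17\tau)$ have bounded overlap. By Lemma \ref{lem:ker},
\[
\cG f\le\cG(\mathbf 1_{\mathbb B_i}f)+C\mathcal K_h|f|\q\text{on }S_i.
\]
The second term is harmless, since
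\[
\int(\mathcal K_h|f|)^2\omega\lesssim\int|f|^2\mathcal M\omega\lesssim\int|f|^2\mathcal M_{r,s}\omega.
\]
For the first term, H\"older's inequality and \eqref{wrest} give
\begin{align*}
\int_{S_i}\cG(\mathbf 1_{\mathbb B_i}f)^2\omega
&\lesssim N^{2\alpha_n(q)+\epsilon}\,\tau^{-n/r}\|\omega\|_{L^r(S_i)}\int_{\mathbb B_i}W^{2s}|f|^2\\
&\lesssim N^{2\alpha_n(q)+\epsilon}\int_{\mathbb B_i}|f|^2\mathcal M_{r,s}\omega.
\end{align*}
In the last step we used that $S_i\subset\mathbb B(z,18\tau)$ for $z\in\mathbb B_i$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:square}: Stein's square function on strictly convex domains}
In the rest of the paper we may assume, by density, that $f$ is a finite linear combination of eigenfunctions. Define
\[
\mathfrak M_\alpha f=\Big(\int_\R|\cL^{iu}f|^2(1+|u|)^{-2\alpha}du\Big)^{1/2}.
\]
Let $\pO\le p<\infty$ and $\alpha>n\gamma(p)=\alpha_n(p)+\frac12$. A dyadic decomposition in $u$ gives
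\[
\mathfrak M_\alpha(\Lambda_k^2f)\lesssim\sum_{N=1,2,4,\dots}N^{1/2-\alpha}\,\cG_N^{h_k}(\Lambda_kf).
\]
We apply \eqref{LP} to $\cL^{iu}f=\sum_k\Lambda_k\cL^{iu}\Lambda_k^2f$, then Proposition \ref{prop:local}, and then \eqref{LP} again. The result is
\begin{equation}\label{main}
\|\mathfrak M_\alpha f\|_{L^p}\lesssim\Big\|\Big(\sum_k\mathfrak M_\alpha(\Lambda_k^2f)^2\Big)^{1/2}\Big\|_{L^p}\lesssim\|f\|_{L^p}.
\end{equation}
Now $R\partial_RS_R^\alpha(\cL)=\mu(\cL/R^2)$ with $\mu(\sigma)=2\alpha\sigma(1-\sigma)_+^{\alpha-1}$. The Mellin transform of $\mu$ is
\[
\int_0^\infty\mu(\sigma)\sigma^{-iu}\frac{d\sigma}\sigma=2\alpha\frac{\Gamma(\alpha)\Gamma(1-iu)}{\Gamma(\alpha+1-iu)}=O((1+|u|)^{-\alpha}).
\]
Plancherel's theorem in $\log R$ gives $\mathfrak S^\alpha(\cL)f\lesssim\mathfrak M_\alpha f$ pointwise. The theorem now follows from \eqref{main}. \qed

\section{Applications of Stein's square function on strictly convex domains}\label{sec:appl}

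The deductions in this section follow the Euclidean arguments of \cite{CGT,Ca}. Mellin inversion and the Cauchy--Schwarz inequality give the pointwise bound
\begin{equation}\label{mellin}
\sup_{t>0}|F(t\cL)f|\lesssim\|F\circ\exp\|_{L^2_s(\R)}\,\mathfrak M_sf.
\end{equation}

\subsection{Proof of Theorem \ref{thm:mult}: Sharp spectral multipliers}
By duality we may assume $p\ge\pO$. Choose $\widetilde\psi\in C_c^\infty(0,\infty)$ equal to $1$ on $\supp\psi$, and put $F_k=\widetilde\psi F(2^k\cdot)$. Then
\[
F(\cL)f=\sum_k\Lambda_kF_k(2^{-k}\cL)\Lambda_k^2f.
\]
By \eqref{mellin},
\[
|F_k(2^{-k}\cL)\Lambda_k^2f|\lesssim\|F\|_{L^2_{s,sloc}}\mathfrak M_s(\Lambda_k^2f).
\]
The theorem follows from \eqref{LP} and the second inequality in \eqref{main}. \qed

\subsection{Proof of Theorem \ref{thm:max} and Corollary \ref{cor:BR}: Maximal operators and Bochner--Riesz means}
The first assertion of Theorem \ref{thm:max} follows from \eqref{mellin} and \eqref{main}.

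For the second, write $(1-\sigma)_+^\alpha=F_0(\sigma)+F_1(\sigma)$ on $[0,\infty)$, where $F_0\in C_c^\infty(\R)$ and $\supp F_1\subset[\frac12,1]$. Lemma \ref{lem:ker} gives $|F_0(\cL/R^2)f|\lesssim\mathcal Mf$ for large $R$. For bounded $R$ the same holds, because only finitely many eigenvalues are involved. Moreover $F_1\circ\exp\in L^2_s(\R)$ for all $s<\alpha+\frac12$, and $\alpha+\frac12>n\gamma(p)$. So the first assertion applies to $F_1$, and Theorem \ref{thm:max} is proved.

In particular, the operators $S_R^\alpha(\cL)$ are uniformly bounded on $L^p$, and by duality on $L^{p'}$. They converge to the identity on finite linear combinations of eigenfunctions, which are dense in both spaces. This proves Corollary \ref{cor:BR}. \qed

\end{document}
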